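\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\Sp}{\mathbf S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\sech}{\operatorname{sech}}

\begin{document}

\title[Singular sets of stationary harmonic and bi-harmonic maps]{Singular sets of stationary harmonic and bi-harmonic maps: sharpness of partial regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

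\begin{abstract}
A stationary harmonic map from an $n$-dimensional domain into a closed manifold is smooth outside a closed set of zero $(n-2)$-dimensional measure. For stationary bi-harmonic maps the same holds with $n-4$ in place of $n-2$. The singular set of a minimizer is one dimension smaller, and it has long been asked whether this is true of all stationary maps. We show that it is not. Every compact null subset of an $(n-2)$-plane in the Euclidean $n$-ball is the singular set of a stationary harmonic map into a closed $C^\infty$ manifold. In particular, the singular set can have dimension $n-2$, and the theorem of Evans and Bethuel is optimal. We prove the corresponding result for extrinsic and intrinsic bi-harmonic maps in codimension $4$, and for extrinsic polyharmonic maps of every order $k$ in codimension $2k$. The maps are strong limits of smooth solutions and have no higher integrability. We also show that an arbitrary compact subset of such a plane is the blow-up set of a sequence of smooth solutions into a fixed target. The key ingredient is a family of bubbles whose scale is a prescribed function, and which solves the equation up to an error that stays smooth as the scale goes to zero.
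\end{abstract}

\maketitle

\section{Introduction}

\subsection{Harmonic, extrinsic and intrinsic bi-harmonic maps}
Let $\cN\subset\R^L$ be a closed $C^\infty$ submanifold with nearest point projection $\Pi$, and let $B_r$ be the ball of radius $r$ about the origin of $\R^n$. For $k\geq1$, the \emph{extrinsic $k$-energy} of $u\in W^{k,2}(B_1,\cN)$ is
\[
E_k(u)=\frac12\int_{B_1}|\nabla^ku|^2\,dx .
\]
Its critical points are the \emph{harmonic maps} for $k=1$, the \emph{extrinsic bi-harmonic maps} for $k=2$, and the \emph{extrinsic $k$-polyharmonic maps} in general. A smooth map is critical exactly when $\Delta^ku\perp T_u\cN$. The \emph{intrinsic bi-harmonic maps} are the critical points in $W^{2,2}(B_1,\cN)$ of
\[
I(u)=\frac12\int_{B_1}|\tau(u)|^2\,dx,
\]
where the tension field $\tau(u)$ is the part of $\Delta u$ tangent to $\cN$. The functionals $E_1$ and $I$ depend only on the metric of $\cN$. We treat two cases side by side:
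\begin{itemize}
\item[(E)] $k\geq1$, the energy is $E_k$, and $e(u)=|\nabla^ku|^2$;
\item[(I)] $k=2$, the energy is $I$, and $e(u)=|\tau(u)|^2$.
\end{itemize}
A \emph{weak solution} is a map $u\in W^{k,2}(B_1,\cN)$ that is critical for the variations $\Pi(u+t\psi)$ with $\psi\in C_c^\infty(B_1,\R^L)$. It is \emph{stationary} if it is also critical for the variations $u\circ(\mathrm{id}+t\xi)$ with $\xi\in C_c^\infty(B_1,\R^n)$. Smooth solutions and local minimizers are stationary. The \emph{singular set} $\Sing(u)$ is the complement of the largest open set on which $u$ is smooth.

The energies are scaling invariant when $n=2k$. In this dimension all weak solutions are smooth, by H\'elein \cite{He91}, Chang--Wang--Yang \cite{CWY99}, Wang \cite{Wa1} and Gastel--Scheven \cite{GS09}. Small solutions are moreover rigid: Laurain and Lin \cite{LL18} deduced from $\eps$-regularity an energy convexity, and hence uniqueness, for extrinsic and intrinsic bi-harmonic maps of small bi-energy from the $4$-ball into spheres. When $n>2k$, $\eps$-regularity applies only near points where the scaled energy becomes small. This paper is about the size of the remaining set.

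\subsection{Partial regularity and blow-up}
For minimizing harmonic maps, Schoen and Uhlenbeck \cite{SU82} proved that $\dim\Sing(u)\leq n-3$. General weak solutions can be discontinuous everywhere, by Rivi\`ere \cite{Ri95}. For the stationary maps that lie between these two classes, Evans \cite{Ev91} (for spheres) and Bethuel \cite{Be93} (for all targets) proved
\begin{equation}\label{bethuel}
\cH^{n-2}(\Sing(u))=0,
\end{equation}
see also Rivi\`ere--Struwe \cite{RS08}. The bi-harmonic theory is parallel. Chang--Wang--Yang \cite{CWY99} (for extrinsic maps into spheres) and Wang \cite{Wa2} obtained
\begin{equation}\label{wang}
\cH^{n-4}(\Sing(u))=0
\end{equation}
for stationary maps, see also Struwe \cite{St08}. Scheven \cite{Sch08} improved this to $\dim\Sing(u)\leq n-5$ for extrinsic minimizers. For $k\geq3$ there are partial results by Angelsberg--Pumberger \cite{AP09} and Gastel \cite{Ga16}.

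It has been a basic open question whether \eqref{bethuel} can be improved to $\dim\Sing(u)\leq n-3$, and likewise \eqref{wang} to $\dim\Sing(u)\leq n-5$. We refer to \cite{Ha97,Lin99,LW08} for background. The obstacle to dimension reduction is bubbling. For a sequence of stationary harmonic maps $u_i\rightharpoonup u$, one has after passing to a subsequence
\[
|\nabla u_i|^2dx\rightharpoonup|\nabla u|^2dx+\nu,
\]
and Lin \cite{Lin99} showed that the \emph{defect measure} $\nu$ is $(n-2)$-rectifiable. He also showed that the dimension bound does improve if $\cN$ carries no harmonic $2$-sphere. Improvements under stability assumptions are discussed in \cite{Li26}, and the strata of the singular set were studied by Naber--Valtorta \cite{NV17}. Li and Tian \cite{LT98} found a balancing formula between $\nu$ and $u$, and Ding--Li--Li \cite{DLL03} showed that $u$ alone need not be stationary. To our knowledge, no stationary harmonic map with $\dim\Sing(u)>n-3$ was known.

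\subsection{Main results}
Let $n>2k$ and $d=n-2k$. We write $x=(y,z)\in\R^d\times\R^{2k}$ and identify $\R^d$ with $\R^d\times\{0\}$.

\begin{thm}\label{THM1}
Consider case {\rm(E)} or {\rm(I)}, and let $K\subset B_1\cap\R^d$ be a nonempty compact set with $\cH^d(K)=0$. Then there are a closed $C^\infty$ manifold $\cN\subset\R^L$ and a stationary solution $u\in W^{k,2}(B_1,\cN)$ such that
\[
\Sing(u)=K .
\]
Moreover:
\begin{enumerate}[\rm(a)]
\item $u$ is the strong $W^{k,2}$-limit of smooth solutions $u_i:\overline{B_1}\to\cN$;
\item for every $x_0\in K$, the maps $u(x_0+r\,\cdot\,)$ converge almost everywhere to a constant as $r\to0$;
\item $u$ is not in $W^{k,p}$ near any point of $K$, for any $p>2$.
\end{enumerate}
The target is diffeomorphic to $\Sp^{n+1}\times\Sp^{2k}$ in case {\rm(E)} and to $\Sp^{n+2}\times\Sp^4$ in case {\rm(I)}.
\end{thm}

There are compact null sets of dimension $d$ in $\R^d$. Together with \eqref{bethuel} and \eqref{wang}, the theorem therefore gives the following.

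\begin{cor}\label{COR1}
For $n\geq3$ there are stationary harmonic maps with $\dim\Sing(u)=n-2$. For $n\geq5$ there are stationary extrinsic, and stationary intrinsic, bi-harmonic maps with $\dim\Sing(u)=n-4$.

For $k=1,2$, a compact set $K\subset B_1\cap\R^{n-2k}$ is the singular set of a stationary critical point of $E_k$, with values in some closed $C^\infty$ manifold, if and only if $\cH^{n-2k}(K)=0$.
\end{cor}

\begin{rem}
For example, a stationary harmonic map on the $3$-ball can be singular on a Cantor set of dimension one, whereas a minimizer has only isolated singularities. For $k=1$ and $n=4$ we get smooth maps on the $4$-ball with $I(u_i)=0$ that converge strongly in $W^{1,2}$ to a map with a two-dimensional singular set. This is a strong form of the lack of coercivity of $I$ discussed in \cite{LL18}.
\end{rem}

Our second result allows $K$ to have positive measure. Let $\omega:\R^{2k}\to\Sp^{2k}$ be the inverse stereographic projection and put $\Theta=\int_{\R^{2k}}e(\omega)\in(0,\infty)$.

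\begin{thm}\label{THM2}
Consider case {\rm(E)} or {\rm(I)}, and let $K\subset B_1\cap\R^d$ be any nonempty compact set. Then there are a closed $C^\infty$ manifold $\cN$ as in Theorem \ref{THM1}, smooth solutions $u_i:\overline{B_1}\to\cN$, and a weak solution $u$ such that $u_i\to u$ weakly in $W^{k,2}(B_1)$ and in $C^\infty_{\rm loc}(B_1\setminus K)$, and
\begin{equation}\label{defect}
e(u_i)\,dx\ \rightharpoonup\ e(u)\,dx+\Theta\,\cH^d\llcorner K .
\end{equation}
The convergence is not uniform near any point of $K$, and $\Sing(u)$ is the boundary of $K$ in $\R^d$.
\end{thm}

Taking $K$ nowhere dense with positive measure, we obtain:

\begin{cor}\label{COR2}
The defect measure of a sequence of smooth harmonic maps from the $3$-ball into a closed manifold can be nonzero and have totally disconnected support. For every $n\geq3$, a weak limit of smooth harmonic maps into a closed manifold can have a singular set of positive $\cH^{n-2}$-measure.
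\end{cor}

\begin{rem}
The target depends on $K$, and it is smooth but not real analytic. We prove nothing about analytic targets, see Appendix \ref{APPB}. Smooth non-analytic targets were used by White \cite{Wh92} and Topping \cite{To04} to produce non-unique blow-up limits. The closest precedents for prescribing a singular set are in the theory of minimal submanifolds, by Simon \cite{Si23} and Liu \cite{Liu21}. There the singularities are modeled on singular cones. Here they are points at which the scale of a bubble vanishes.
\end{rem}

The construction has two steps. We choose a smooth function $\lambda(y)\geq0$ that vanishes exactly on $K$, to infinite order, and start from the map $\omega(z/\lambda(y))$. First we correct this map by solving the linearized equation in $z$ repeatedly. The corrections are allowed to grow in $z/\lambda$, so no solvability condition restricts $\lambda$. This way of improving a bubble of prescribed scale goes back to the work of Krieger--Schlag--Tataru \cite{KST08} on wave maps. It produces a sphere-valued map whose equation has a $C^\infty$ right-hand side, even on $K$. Second, we add components that encode the point $x$, and we absorb the right-hand side into the geometry of the target. We carry out both steps with $\lambda+\eps$ in place of $\lambda$. If $K$ is a null set, no energy is lost as $\eps\to0$, and so the limit is stationary.

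Section \ref{s2} contains the first step and Section \ref{s3} the second. Theorems \ref{THM1} and \ref{THM2} are proved in Section \ref{s4}. The analysis of the linearized operator is deferred to Appendix \ref{APPA}, and Appendix \ref{APPB} collects some remarks and questions.

\section{Approximate solutions into spheres}\label{s2}

From now on $K\subset B_1\cap\R^d$ is a nonempty compact set. For maps into $\Sp^{2k}\subset\R^{2k+1}$ one has $|\tau(v)|^2=|\Delta v|^2-|\nabla v|^4$. Hence the $L^2$-gradient of the energy is
\begin{equation}\label{EL}
\cE(v)=(\mathrm{Id}-v\otimes v)\big((-\Delta)^kv+2\iota\operatorname{div}(|\nabla v|^2\nabla v)\big),
\end{equation}
where $\iota=0$ in case (E) and $\iota=1$ in case (I). We write $\cE_z$ for the same operator on $\R^{2k}$, involving only $z$-derivatives. We will use the following structure: $\cE(v)$ is a polynomial in $v$ and its derivatives, each monomial carries exactly $2k$ derivatives, and in each monomial of $\cE-\cE_z$ at least two of them are $y$-derivatives.

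\subsection{The bubble}
Let
\[
\omega(w)=\frac{(2w,\,1-|w|^2)}{1+|w|^2},\qquad w\in\R^{2k},
\]
and let $\mathbf s=(0,-1)$ be its value at infinity. The group $O(2k)$ acts on $\R^{2k}$, and it acts on $\R^{2k+1}$ fixing the last coordinate. A field $\phi:\R^{2k}\to\R^{2k+1}$ is \emph{admissible} if it is equivariant and $\phi\cdot\omega=0$. Put $\langle w\rangle=(1+|w|^2)^{1/2}$. For $\gamma\in\R$, let $\cS^\gamma$ be the Fr\'echet space of smooth admissible fields with
\[
|\partial^\alpha\phi|\leq C_\alpha\langle w\rangle^{\gamma-|\alpha|}\quad\text{for all }\alpha .
\]
Let $\cL$ be the linearization of $\cE_z$ at $\omega$, acting on admissible fields. The next result is proved in Appendix \ref{APPA}.

\begin{thm}\label{linear}
We have $\cE_z(\omega)=0$. For each integer $j\geq1$ there is a linear operator $\mathcal G_j$ with $\cL\mathcal G_j=\mathrm{Id}$ that maps $\cS^{\gamma-2k}$ continuously into $\cS^\gamma$ for every $\gamma\in(j,j+1)$.
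\end{thm}

\subsection{The scale function}
Let $\delta$ be a regularized distance to $K$ in $\R^d$ \cite[Chapter VI, Theorem 2]{Stein}. Thus $\delta$ is smooth off $K$, is comparable to $\operatorname{dist}(\cdot,K)$, and satisfies $|\partial^\beta\delta|\leq C_\beta\delta^{1-|\beta|}$. Put $\lambda_0=e^{-1/\delta}$ off $K$ and $\lambda_0=0$ on $K$. For $0<\eps\leq1$ define
\[
\lambda=\lambda_0(y)+\eps,\qquad \varrho=(\lambda^2+|z|^2)^{1/2},\qquad \Omega(y,z)=\omega(z/\lambda).
\]
We work on $D=\{|y|<3,\ |z|<3\}$. All objects in this section are families indexed by $\eps$, and \emph{all constants are independent of $\eps$}. Since $|\partial^\beta\lambda_0|\leq C_\beta\lambda_0\delta^{-2|\beta|}$ and $\delta^{-1}=|\log\lambda_0|$, we have
\begin{equation}\label{lambda}
|\partial_y^\beta\log\lambda|\leq C_{\beta,\eta}\lambda^{-\eta}\qquad\text{for all }\beta\text{ and all }\eta\in(0,1].
\end{equation}

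For $j\in\mathbf Z$, let $\cA^j$ be the class of families $\phi$ of smooth scalar or vector valued functions on $D$ such that
\begin{equation}\label{class}
|\partial_z^\alpha\partial_y^\beta\phi|\leq C_{\alpha,\beta,\eta}\,\lambda^{1-\eta}\varrho^{\,j-1-|\alpha|}\qquad\text{for all }\alpha,\beta\text{ and all }\eta\in(0,1].
\end{equation}
Let $\cA^\infty=\bigcap_j\cA^j$, and write $\tilde\phi(y,w)=\phi(y,\lambda w)$.

\begin{lemma}\label{algebra}
The following hold.
\begin{enumerate}[\rm(i)]
\item $\cA^{j+1}\subset\cA^j$, $\ \partial_y\cA^j\subset\cA^j$, $\ \partial_z\cA^j\subset\cA^{j-1}$, and $\cA^i\cdot\cA^j\subset\cA^{i+j}$.
\item If $j\geq1$, $\phi\in\cA^j$, and $F$ is a smooth function with $F(0)=0$, then $F(\phi)\in\cA^j$.
\item $\phi\in\cA^j$ if and only if, for all $\alpha,\beta,\eta$,
\begin{equation}\label{classw}
|\partial_w^\alpha\partial_y^\beta\tilde\phi|\leq C_{\alpha,\beta,\eta}\,\lambda^{j-\eta}\langle w\rangle^{j-1-|\alpha|}.
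\end{equation}
In particular $\Omega-\mathbf s\in\cA^0$.
\item An element of $\cA^j$ that vanishes on $\{\varrho\leq r\}$, for a fixed $r>0$, lies in $\cA^\infty$. Every element of $\cA^\infty$ is bounded in $C^l(D)$ for every $l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (i) and (iv) follow from the Leibniz rule and $\lambda\leq\varrho\leq C$. In (ii), $\phi$ is bounded, so the claim follows from the chain rule and (i). For (iii), note that $\varrho=\lambda\langle w\rangle$, that $\partial_w=\lambda\partial_z$, and that
\[
\partial_y|_w=\partial_y|_z+(\partial_y\log\lambda)\,z\cdot\partial_z,\qquad z\cdot\partial_z=w\cdot\partial_w .
\]
The operator $z\cdot\partial_z$ preserves both sets of bounds. By \eqref{lambda}, the factors $\partial_y^\beta\log\lambda$ only change $\eta$, which is arbitrary. Finally, $|\partial^\alpha(\omega-\mathbf s)|\leq C_\alpha\langle w\rangle^{-1-|\alpha|}$.
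\end{proof}

\subsection{Solving the equation to infinite order}
We call a family $\phi$ on $D$ admissible if it is equivariant in $z$ and $\phi\cdot\Omega=0$. Let $\cL_\lambda$ be the linearization of $\cE_z$ at $\Omega$. In the variable $w$ it is the operator $\lambda^{-2k}\cL$.

\begin{lemma}\label{solve}
Let $j\geq2$ and let $F\in\cA^{j-2k}$ be admissible. Then there is an admissible $\phi\in\cA^j$ with $\cL_\lambda\phi-F\in\cA^\infty$.
\end{lemma}

\begin{proof}
Multiply $F$ by a radial cut-off in $z$ that equals $1$ for $|z|\leq2$ and has compact support in $|z|<3$. By Lemma \ref{algebra}(iv), this changes $F$ by an element of $\cA^\infty$. Extend the product by zero and call it $F$ again. By \eqref{classw}, for $0<\eta<1$ every seminorm of $\partial_y^\beta(\lambda^{2k}\tilde F)(y,\cdot)$ in $\cS^{j-1+\eta-2k}$ is $O(\lambda^{j-\eta})$. Define
\[
\tilde\phi(y,\cdot)=\mathcal G_{j-1}\big(\lambda^{2k}\tilde F(y,\cdot)\big).
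\]
Then $\cL_\lambda\phi=F$. The operator $\mathcal G_{j-1}$ is continuous and independent of $y$, so it commutes with $\partial_y|_w$. Theorem \ref{linear} gives
\[
|\partial_w^\alpha\partial_y^\beta\tilde\phi|\leq C\lambda^{j-\eta}\langle w\rangle^{j-1+\eta-|\alpha|}.
\]
On $D$ we have $\langle w\rangle^\eta\leq C\lambda^{-\eta}$. Hence $\phi\in\cA^j$.
\end{proof}

For admissible $\phi$, define the sphere-valued map $v[\phi]$ and the admissible field $\cR(\phi)$ by
\[
v[\phi]=\frac{\Omega+\phi}{\sqrt{1+|\phi|^2}},\qquad \cR(\phi)=(\mathrm{Id}-\Omega\otimes\Omega)\,\cE(v[\phi]).
\]

\begin{lemma}\label{lin}
We have $\cR(0)\in\cA^{2-2k}$. If $j\geq2$ and $\phi\in\cA^2$, $\phi'\in\cA^j$ are admissible, then
\begin{equation}\label{lineq}
\cR(\phi+\phi')-\cR(\phi)-\cL_\lambda\phi'\in\cA^{j+2-2k}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\cE_z(\Omega)=0$, only monomials with at most $2k-2$ derivatives in $z$ contribute to $\cE(\Omega)$. They lie in $\cA^{2-2k}$ by Lemma \ref{algebra}.

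The function $\nu(\phi)=(1+|\phi|^2)^{-1/2}$ satisfies $\nu(0)=1$ and $\nabla\nu(0)=0$. By Lemma \ref{algebra}(ii),
\[
\nu(\phi+\phi')-\nu(\phi)=\phi'\cdot\int_0^1\nabla\nu(\phi+t\phi')\,dt\in\cA^{j+2}.
\]
It follows that $v[\phi]-\Omega\in\cA^2$ and $v[\phi+\phi']-v[\phi]-\phi'\in\cA^{j+2}$. Insert this into the polynomial \eqref{EL}. Modulo $\cA^{j+2-2k}$, the difference $\cE(v[\phi+\phi'])-\cE(v[\phi])$ is the linearization of $\cE$ at $\Omega$ applied to $\phi'$. In this linearization, the terms containing $y$-derivatives also lie in $\cA^{j+2-2k}$. What remains is $\cL_\lambda\phi'$, which is orthogonal to $\Omega$.
\end{proof}

\begin{prop}\label{approx}
There is a family of smooth maps $v=v_\eps:D\to\Sp^{2k}$ such that
\[
v-\Omega\in\cA^2\qquad\text{and}\qquad h:=\cE(v)\in\cA^\infty .
\]
\end{prop}

\begin{proof}
We first construct admissible $\phi_i\in\cA^{2i}$, $i\geq1$, whose partial sums $\phi^{(i)}=\phi_1+\dots+\phi_i$ satisfy
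\begin{equation}\label{induct}
\cR(\phi^{(i)})\in\cA^{2i+2-2k}.
\end{equation}
For $\phi^{(0)}=0$, \eqref{induct} is the first claim of Lemma \ref{lin}. Given \eqref{induct}, Lemma \ref{solve} yields $\phi_{i+1}\in\cA^{2i+2}$ with $\cL_\lambda\phi_{i+1}+\cR(\phi^{(i)})\in\cA^\infty$. Then \eqref{lineq} gives \eqref{induct} for $i+1$.

We now sum the series as in Borel's lemma. Let $\zeta\in C_c^\infty([0,1))$ equal $1$ near $0$. By \eqref{lambda},
\[
|\partial_z^\alpha\partial_y^\beta\zeta(\varrho/r)|\leq C_{\alpha,\beta,\eta}\lambda^{-\eta}\varrho^{-|\alpha|}\qquad\text{uniformly in }r>0.
\]
Since $\varrho\leq r$ on the support of $\zeta(\varrho/r)$, we can choose $r_l\in(0,2^{-l})$ so small that
\begin{equation}\label{borel}
\big|\partial_z^\alpha\partial_y^\beta\big(\zeta(\varrho/r_l)\phi_l\big)\big|\leq2^{-l}\lambda^{1-1/l}\varrho^{\,2l-2-|\alpha|}\qquad\text{for }|\alpha|+|\beta|\leq l.
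\end{equation}
Put $\phi=\sum_{l\geq1}\zeta(\varrho/r_l)\phi_l$. For each $\eps$ this is a finite sum, because $\varrho\geq\eps$, and it is admissible.

Fix $i\geq1$. The tail $\sum_{l>i}\zeta(\varrho/r_l)\phi_l$ lies in $\cA^{2i+1}$. Indeed, each term does, and for given $\alpha,\beta,\eta$ all but finitely many terms are controlled by \eqref{borel}, since $\lambda\leq\varrho\leq1$ on their supports. Also $(1-\zeta(\varrho/r_l))\phi_l\in\cA^\infty$ for each $l$. Therefore $\phi-\phi^{(i)}\in\cA^{2i+1}$, and in particular $\phi\in\cA^2$. By \eqref{lineq} and \eqref{induct}, $\cR(\phi)\in\cA^{2i+1-2k}$. As $i$ is arbitrary, $\cR(\phi)\in\cA^\infty$.

Let $v=v[\phi]$. The vector $h=\cE(v)$ is orthogonal to $\Omega+\phi$, so
\[
h=\cR(\phi)-(\cR(\phi)\cdot\phi)\,\Omega\in\cA^\infty. \qedhere
\]
\end{proof}

We say that a family is \emph{bounded in $C^\infty$} if it is bounded in $C^l$ for every $l$. The maps $v_\eps$ do not have this property. However, by Lemma \ref{algebra},
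\begin{equation}\label{key}
\begin{gathered}
\text{the product of any derivative of $h$ with any polynomial in $v$}\\
\text{and its derivatives is bounded in $C^\infty(D)$.}
\end{gathered}
\end{equation}
Besides $h\cdot v=0$, this is the only property of $v$ and $h$ used in the next section.

\section{Construction of the target}\label{s3}

We will add components to $v$ so that the resulting map is an embedding. The part of its equation tangent to the image is solved by the choice of the new components, and the normal part by the choice of the target. We begin with two elementary lemmas.

\begin{lemma}\label{base}
Let $Z=Z_\eps:\R^n\to\R^n$ be supported in $B_2$ and bounded in $C^\infty$. For every sufficiently large $R$ there are diffeomorphisms $X=R(\mathrm{id}+\xi_\eps)$ of $\R^n$ such that $\xi_\eps$ is bounded in $C^\infty$, $\|\xi_\eps\|_{C^2}\leq CR^{-2}$, and
\begin{equation}\label{tang}
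(-\Delta)^kX\cdot\partial_\mu X=Z_\mu,\qquad\mu=1,\dots,n.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Gamma=c|x|^{2k-n}$ be the fundamental solution of $(-\Delta)^k$. By Schauder theory, convolution with $\Gamma$ is bounded from the functions in $C^{l,1/2}$ supported in $\overline{B_2}$ to $C^{l+2,1/2}(\R^n)$. Equation \eqref{tang} follows from
\[
\xi=R^{-2}\,\Gamma*\big(((\mathrm{Id}+D\xi)^{T})^{-1}Z\big).
\]
For large $R$, the right-hand side is a contraction of a small fixed ball in $C^{2,1/2}(\R^n)$, on which $|D\xi|\leq\frac12$. The fixed point has norm $O(R^{-2})$. The same formula then bounds its $C^{l,1/2}$-norms by induction on $l$.
\end{proof}

\begin{lemma}\label{glue}
Let $M$ be the product of a Euclidean space and a sphere. Let $\Psi_\eps:M\to\R$ be bounded in $C^\infty$ and supported in a fixed compact set. Then there are $\eps_i\to0$ and $\Psi\in C_c^\infty(\R\times M)$ such that $\Psi(t,\cdot)=\Psi_{\eps_i}$ for all $t$ near $t_i=2^{-i}$.
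\end{lemma}

\begin{proof}
By the Arzel\`a--Ascoli theorem, there are $\eps_i\to0$ and a smooth $\Psi_*$ with $\|\Psi_{\eps_i}-\Psi_*\|_{C^i}\leq2^{-i^2}$. Let $\zeta_0\in C_c^\infty(\R)$ equal $1$ on $[-1,1]$, and let $\zeta_1\in C_c^\infty((\frac34,\frac43))$ equal $1$ near $1$. The series
\[
\Psi(t,\cdot)=\zeta_0(t)\Psi_*+\sum_{i\geq1}\zeta_1(2^it)\,(\Psi_{\eps_i}-\Psi_*)
\]
converges in every $C^l$, and the terms of the sum have disjoint supports.
\end{proof}

Fix $\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B_{3/2}$. Let $v$ and $h$ be as in Proposition \ref{approx}. We treat the extrinsic case first.

\begin{prop}\label{ext}
In case {\rm(E)} there are a closed submanifold $\cN\subset\R^{n+3}\times\R^{2k+1}$ diffeomorphic to $\Sp^{n+1}\times\Sp^{2k}$, a sequence $\eps_i\to0$, and smooth solutions
\[
u_i=(U_i,v_{\eps_i}):B_{3/2}\to\cN
\]
such that $U_i$ is bounded in $C^\infty$.
\end{prop}

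\begin{proof}
Let $W$ be a polynomial on $\R^n$ with $(-\Delta)^kW=1$. By \eqref{key}, we may apply Lemma \ref{base} to
\[
Z_\mu=-\chi\,(h\cdot\partial_\mu v+\partial_\mu W).
\]
Put $u=(X,W,v)$. Since $h$ is the part of $(-\Delta)^kv$ tangent to the sphere, \eqref{tang} gives
\begin{equation}\label{horizontal}
(-\Delta)^ku\cdot\partial_\mu u=0\qquad\text{in }B_{3/2}.
\end{equation}
For $(q,p)\in\R^n\times\Sp^{2k}$ define
\[
\Psi_\eps(q,p)=\chi(x)\big(W(x)-p\cdot h(x)\big),\qquad x=X^{-1}(q).
\]
This family is bounded in $C^\infty$ and has support in a fixed compact set. Let $\cN_\eps=\{(q,\Psi_\eps(q,p),p)\}$ be its graph. As $v\cdot h=0$, the map $u$ sends $B_{3/2}$ into $\cN_\eps$. The tangent space of $\cN_\eps$ at $u(x)$ is spanned by the vectors $\partial_\mu u(x)$ and the vectors
\[
(0,\,-\theta\cdot h(x),\,\theta),\qquad\theta\in T_{v(x)}\Sp^{2k}.
\]
The scalar product of the latter with $(-\Delta)^ku$ is $-\theta\cdot h+\theta\cdot(-\Delta)^kv=0$. Together with \eqref{horizontal}, this shows that $u$ is $k$-polyharmonic into $\cN_\eps$.

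Take $\eps_i$ and $\Psi(t,q,p)$ from Lemma \ref{glue}. Let $\Sigma\subset\R^{n+2}$ be a smooth hypersurface, diffeomorphic to $\Sp^{n+1}$, that contains a very large disk of $\R^{n+1}\times\{0\}$. We use $(t,q)$ as coordinates on this disk and extend $\Psi$ by zero to $\Sigma\times\Sp^{2k}$. Set
\[
\cN=\{(\sigma,\Psi(\sigma,p),p):\sigma\in\Sigma,\ p\in\Sp^{2k}\},\qquad u_i=(t_i,X_{\eps_i},0,W,v_{\eps_i}).
\]
Near the image of $u_i$, the manifold $\cN$ is the product of a $t$-interval with $\cN_{\eps_i}$. Hence $u_i$ is a solution.
\end{proof}

In the intrinsic case we change the curvature of the target along the image, while keeping the metric fixed there to first order.

\begin{prop}\label{int}
In case {\rm(I)} there are a smooth metric on $\cN=\Sp^{n+2}\times\Sp^4$, a sequence $\eps_i\to0$, and smooth solutions $u_i=(U_i,v_{\eps_i}):B_{3/2}\to\cN$ with the following properties. The maps $U_i$ take values in a fixed coordinate ball and are bounded in $C^\infty$, and in these coordinates
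\[
|\tau(u_i)|^2=|\Delta U_i|^2+|\tau(v_{\eps_i})|^2 .
\]
\end{prop}

\begin{proof}
Let $W=|x|^2/(2n)$, so that $\Delta W=1$. Apply Lemma \ref{base} to $Z_\mu=-\chi\,h\cdot\partial_\mu v$. Consider $u=(X,W,v)$ as a map into $M=\R^n\times\R\times\Sp^4$, with coordinates $(q,\sigma,p)$ and product metric $g_0$. Its tension field is $\tau=(\Delta X,1,\tau(v))$, and the $L^2$-gradient of $I$ at $u$ is $T=(\Delta^2X,0,h)$. By \eqref{tang}, $T$ is orthogonal to the vectors $\partial_\mu u$ in $B_{3/2}$.

We regard functions of $x$ as functions on $M$ through $x=X^{-1}(q)$. The two functions
\[
\Phi_1=p\cdot h(x),\qquad\Phi_2=\sigma-W(x)
\]
vanish on the image of $u$. Along $u|_{B_{3/2}}$ we have
\begin{equation}\label{TPhi}
g_0(T,\cdot)=d\Phi_1 .
\end{equation}
Indeed, both sides vanish on $\partial_\mu u$ and on $\partial_\sigma$, and they agree on $T_v\Sp^4$. With $Y=(DX)^{-1}\Delta X$, put
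\[
a=d\Phi_2(\tau)=1-Y\cdot\nabla W,\qquad b=d\Phi_1(\tau)=h\cdot\tau(v)+v\cdot\partial_Yh .
\]
Since $Y=O(R^{-2})$, we may fix $R$ so large that $a\geq\frac12$ on $B_2$. The families $a$ and $b$ are bounded in $C^\infty(B_2)$ by \eqref{key}. Let $\zeta\in C_c^\infty(\R)$ equal $1$ on $[-1,1]$, and define
\[
f_\eps=\frac{2\chi(x)\zeta(\sigma)}{|DX|^2}\left(\frac{\Phi_1\Phi_2}{a}-\frac{b\,\Phi_2^2}{2a^2}\right),\qquad g=e^{f_\eps}|dq|^2+d\sigma^2+g_{\Sp^4}.
\]
The family $f=f_\eps$ is bounded in $C^\infty$ and has support in a fixed compact set. Along $u|_{B_{3/2}}$ it satisfies
\begin{equation}\label{jets}
f=0,\qquad df=0,\qquad\nabla^2f(\partial_\mu u,\cdot)=0,\qquad\tfrac12|DX|^2\,\nabla^2f(\tau,\cdot)=d\Phi_1 .
\end{equation}

The Levi-Civita connections of $g$ and $g_0$ differ by the symmetric tensor $\Lambda$ with
\[
\Lambda(V,V)=df(V)\,V^q-\tfrac12e^f|V^q|^2\operatorname{grad}_gf,
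\]
where $V^q$ is the $\R^n$-component of $V$. Thus $\tau_g(u')=\tau_{g_0}(u')+\sum_\mu\Lambda(\partial_\mu u',\partial_\mu u')$ for every map $u'$, and in particular $\tau_g(u)=\tau$. Let $u_t$ be a variation of $u$, compactly supported in $B_{3/2}$, with velocity $\phi$. By \eqref{jets}, along $u_t$ we have $f=O(t^2)$ and $df=t\,\nabla^2f(\phi,\cdot)+O(t^2)$, and also $df(\partial_\mu u_t)=O(t^2)$. Therefore
\[
\frac d{dt}\Big|_{t=0}\frac12\int|\tau_g(u_t)|_g^2\,dx=\int\Big(g_0(T,\phi)-\tfrac12|DX|^2\,\nabla^2f(\tau,\phi)\Big)dx .
\]
This vanishes by \eqref{TPhi} and \eqref{jets}. So $u$ is intrinsic bi-harmonic into $(M,g)$.

Lemma \ref{glue}, applied to $f_\eps$, gives $\eps_i\to0$ and a function $f(t,q,\sigma,p)$. The metric
\[
dt^2+e^f|dq|^2+d\sigma^2+g_{\Sp^4}
\]
on $\R^{n+2}\times\Sp^4$ is the standard product outside a compact set. Its restriction to a large ball times $\Sp^4$ therefore extends to a metric on $\Sp^{n+2}\times\Sp^4$. Near $t=t_i$ it is the Riemannian product of an interval with $(M,g)$ for $\eps=\eps_i$. Hence $u_i=(t_i,X_{\eps_i},W,v_{\eps_i})$ is a solution, and the formula for $|\tau(u_i)|^2$ follows from $\tau_g(u)=\tau$ and $g=g_0$ along $u$.
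\end{proof}

\section{Singular sets and blow-up sets}\label{s4}

In this section we let $\eps_i\to0$. Let $\cN$ and $u_i=(U_i,v_i)$, with $v_i=v_{\eps_i}$, be given by Proposition \ref{ext} or \ref{int}. In case (I) we embed $\cN$ isometrically by Nash's theorem. We will use the Gagliardo--Nirenberg inequality
\begin{equation}\label{GN}
\|\nabla^lF\|_{L^{2k/l}(B_1)}\leq C\|F\|_{L^\infty(B_1)}^{1-l/k}\|F\|_{W^{k,2}(B_1)}^{l/k},\qquad1\leq l\leq k.
\end{equation}
It implies that, for uniformly bounded maps, boundedness and strong convergence in $W^{k,2}$ are preserved under composition with a smooth map. We may therefore check these properties on $U_i$ and $v_i$.

Since $v_\eps-\mathbf s\in\cA^0$, the maps $v_i$ are bounded in $C^\infty$ on compact subsets of $D\setminus K$. After passing to a subsequence, $U_i\to U$ in $C^\infty(\overline{B_1})$ and $v_i\to v_0$ in $C^\infty_{\rm loc}(D\setminus K)$. Let $u=(U,v_0)$. This is a smooth solution in $B_1\setminus K$.

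\begin{lemma}\label{slice}
For all $|y|<3$,
\begin{equation}\label{sliceeq}
\int_{|z|<3}|\nabla^kv_\eps-\nabla_z^k\Omega|^2\,dz\leq C\lambda(y).
\end{equation}
In case {\rm(I)} the same bound holds for $\tau(v_\eps)-\tau_z(\Omega)$, where $\tau_z$ is the tension field in the variable $z$.
\end{lemma}

\begin{proof}
We have $v_\eps-\Omega\in\cA^2$ and $\Omega-\mathbf s\in\cA^0$. By Lemma \ref{algebra}, both differences lie in $\cA^{1-k}$, so they are bounded by $C\lambda^{3/4}\varrho^{-k}$. Finally, $\int_{|z|<3}\varrho^{-2k}dz\leq C(1+|\log\lambda|)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM2}]
\emph{Convergence.} By scaling invariance,
\[
\int_{\R^{2k}}|\nabla_z^k\Omega|^2dz=\int_{\R^{2k}}|\nabla^k\omega|^2dw<\infty .
\]
Together with \eqref{sliceeq}, this gives
\begin{equation}\label{dom}
\int_{|z|<3}|\nabla^kv_i|^2\,dz+\int_{|z|<3}e(v_i)\,dz\leq C\qquad\text{for all }i\text{ and }y.
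\end{equation}
Thus $u_i$ is bounded in $W^{k,2}(B_1)$ and converges weakly to $u$.

If $y\notin K$, then $v_i\to v_0$ smoothly near the slice $\{y\}\times\{|z|\leq2\}$. If $y\in K$, then $\lambda(y)=\eps_i$. In this case \eqref{class} shows that $v_0-\mathbf s$ vanishes with all its derivatives at $(y,z)$ for $z\neq0$, and Lemma \ref{slice} shows that $e(v_i)(y,\cdot)\,dz$ converges to $\Theta$ times the Dirac mass at $z=0$. By \eqref{dom} we may integrate these limits in $y$. As $e(u_i)-e(v_i)$ converges uniformly, we obtain \eqref{defect}.

\emph{The singular set.} The bounds $v_\eps-\Omega\in\cA^2$ and $v_\eps-\mathbf s\in\cA^0$ give
\begin{equation}\label{pointwise}
|v_\eps(y,0)-\omega(0)|\leq C\lambda(y),\qquad|v_\eps(y,z)-\mathbf s|\leq C\lambda(y)^{1/2}/|z| .
\end{equation}
In the limit these hold for $v_0$ off $K$, with $\lambda_0$ in place of $\lambda$. Let $y_0\in K$. Then $v_i(y_0,0)\to\omega(0)=-\mathbf s$, while $v_i(y_0,z)\to\mathbf s$ for $z\neq0$. So the convergence is not uniform near $(y_0,0)$.

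If $y_0$ is an interior point of $K$ in $\R^d$, then $v_0=\mathbf s$ almost everywhere near $(y_0,0)$, and $u$ is smooth there. If $y_0$ is a boundary point, then $v_0(y,0)\to-\mathbf s$ as $y\to y_0$ with $y\notin K$, while $v_0(y_0,z)=\mathbf s$ for $z\neq0$. All these are points at which $v_0$ is smooth. Hence $u$ has no continuous representative near $(y_0,0)$.

\emph{The equation.} By \eqref{GN}, the first variation of the energy at $u$ along $\Pi(u+t\psi)$ has the form
\[
\delta(\psi)=\sum_{l=0}^k\int F_l\cdot\nabla^l\psi\,dx,\qquad F_l\in L^{2k/(2k-l)}(B_1).
\]
It vanishes if $\psi$ is supported away from $\{z=0\}$. Let $\zeta:\R\to[0,1]$ be smooth, with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$, and put $\zeta_j=\zeta(j^{-1}\log(1/|z|))$. Then $\zeta_j=1$ near $\{z=0\}$, $\zeta_j\to0$ almost everywhere, and
\[
\int_{B_1}|\nabla^l\zeta_j|^{2k/l}dx\leq Cj^{1-2k/l}\to0\qquad\text{for }1\leq l\leq k.
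\]
Hence $\delta(\psi)=\delta(\zeta_j\psi)\to0$ for every $\psi\in C_c^\infty(B_1,\R^L)$. So $u$ is a weak solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM1}]
Now $\cH^d(K)=0$. Then $K$ has empty interior in $\R^d$, and Theorem \ref{THM2} gives a weak solution $u$ with $\Sing(u)=K$.

For almost every $y$ we have $y\notin K$, and thus
\[
\int_{|z|\leq2}|\nabla^k(v_i-v_0)|^2\,dz\to0 .
\]
These integrals are uniformly bounded by \eqref{dom}. By dominated convergence, $u_i\to u$ strongly in $W^{k,2}(B_1)$, which is (a). By \eqref{GN}, also $\nabla^lu_i\to\nabla^lu$ in $L^{2k/l}$ for $1\leq l\leq k$.

Let $\xi\in C_c^\infty(B_1,\R^n)$ and let $F\in W^{k,2}(B_1,\cN)$. After a change of variables, the derivative at $t=0$ of the energy of $F\circ(\mathrm{id}+t\xi)$ is a finite sum of integrals
\[
\int c(x,F)\,\big(\nabla^{l_1}F,\dots,\nabla^{l_m}F\big)\,dx,\qquad1\leq l_j\leq k,\quad l_1+\dots+l_m\leq2k,
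\]
where the $c$ are smooth multilinear forms determined by $\xi$ and $\cN$. This sum vanishes for the smooth solutions $F=u_i$, and it passes to the limit by H\"older's inequality. Hence $u$ is stationary.

Finally, let $x_0=(y_0,0)\in K$, so that $\lambda_0(y)\leq e^{-c/|y-y_0|}$. By \eqref{pointwise}, $v_0(y_0+ry,rz)\to\mathbf s$ as $r\to0$ whenever $z\neq0$. This proves (b). For $y\notin K$ close to $y_0$, \eqref{sliceeq} gives
\[
\int_{|z|\leq\lambda_0(y)}|\nabla^kv_0|^2\,dz\geq c>0 .
\]
By H\"older's inequality, the integral of $|\nabla^kv_0|^p$ over the same ball is at least $c\,\lambda_0(y)^{-k(p-2)}$. For $p>2$ this function is not integrable near $y_0$. Since $v_0$ is a smooth function of $u$, this proves (c).
\end{proof}

\appendix
\section{The linearized operator at the bubble}\label{APPA}

We prove Theorem \ref{linear}. Through $\omega$, we identify admissible fields with equivariant tangent vector fields $V$ on $\Sp^{2k}$. Write $s=\log|w|$, $\theta=w/|w|$ and
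\[
\omega=(\theta\sin\psi,\cos\psi),\qquad\mathbf e=(\theta\cos\psi,-\sin\psi),\qquad\sin\psi=\sech s .
\]
Away from the origin, an admissible field has the form $\varphi(s)\mathbf e$. The field $V_0=w\cdot\nabla\omega=(\sech s)\,\mathbf e$ is the tangential part of the constant vector $\mathbf s$.

We use the conformal covariance of $(-\Delta)^k$ on $\R^{2k}$, see \cite{Bec93}:
\[
(-\Delta)^k(F\circ\omega)=\Big(\frac2{1+|w|^2}\Big)^{2k}(\mathsf PF)\circ\omega .
\]
Here $\mathsf P$ acts on spherical harmonics of degree $\ell$ as multiplication by
\[
p_\ell=\ell(\ell+1)\cdots(\ell+2k-1).
\]

\begin{lemma}\label{hessian}
We have $\cE_z(\omega)=0$. The quadratic form $Q(V)=\int V\cdot\cL V\,dw$, defined for compactly supported admissible fields, extends continuously to admissible fields in $W^{k,2}(\Sp^{2k})$. If such a field $V\neq0$ is $L^2(\Sp^{2k})$-orthogonal to $V_0$, then $Q(V)>0$.
\end{lemma}

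\begin{proof}
In case (E), the coordinate functions of the sphere have degree one. So $(-\Delta)^k\omega$ is parallel to $\omega$, and $\cE_z(\omega)=0$. Linearizing \eqref{EL} gives
\[
Q(V)=\int_{\Sp^{2k}}V\cdot(\mathsf P-p_1)V=\sum_{\ell\geq0}(p_\ell-p_1)\|V^{(\ell)}\|_{L^2}^2,
\]
where $V^{(\ell)}$ is the component of degree $\ell$ of $V:\Sp^{2k}\to\R^{2k+1}$. By equivariance, the mean $V^{(0)}$ is parallel to $\mathbf s$. It vanishes because $\int V\cdot\mathbf s=\int V\cdot V_0=0$. Hence $Q(V)\geq0$, and equality forces $V$ to be linear. An equivariant linear map has the form $p\mapsto(c_1p',c_2p_{2k+1})$, where $p=(p',p_{2k+1})$. It is tangent to the sphere only if $c_1=c_2=0$.

In case (I), $\mathsf P=\Delta^2-2\Delta$ on $\Sp^4$, and $\int|\nabla v|^4$ is conformally invariant. For a map $v:\Sp^4\to\Sp^4$ that is the identity near $\mathbf s$, the intrinsic bi-energy of $v\circ\omega$ therefore equals
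\[
\frac12\int_{\Sp^4}|\tau(v)|^2+\int_{\Sp^4}|\nabla v|^2 .
\]
The identity is harmonic, so it is critical for both terms. Thus $\cE_z(\omega)=0$ and
\[
Q(V)=\|JV\|_{L^2}^2+2\langle JV,V\rangle_{L^2},
\]
where $J=\nabla^*\nabla-3$ is the Jacobi operator of the identity. An admissible field is the gradient of a zonal function. On the gradient of a spherical harmonic of degree $\ell$, the operator $J$ acts by $\ell(\ell+3)-6$. The zonal harmonic of degree one gives $V_0$, and $\ell(\ell+3)-6\geq4$ for $\ell\geq2$.
\end{proof}

Define the ordinary differential operator $\mathsf L$ by $|w|^{2k}\cL(\varphi\mathbf e)=(\mathsf L\varphi)\mathbf e$. It is symmetric with respect to $ds$, since $\cL$ is the Hessian of the energy and $dw=|w|^{2k}ds\,d\theta$. Scaling invariance gives $\mathsf L(\sech s)=0$. As $s\to\pm\infty$, we have $\mathbf e=\mp(\theta,0)+O(e^{-|s|})$ and $|w|^l\nabla^l\omega=O(e^{-|s|})$ for $l\geq1$, together with all derivatives in $(s,\theta)$. Computing $|w|^{2k}(-\Delta)^k(\varphi\theta)$ in polar coordinates, we find
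\[
\mathsf L=\pi(\partial_s)+\sum_{i<2k}a_i(s)\partial_s^i,\qquad\pi(\nu)=\prod_{l=0}^{k-1}\big((2l+1)^2-\nu^2\big),
\]
where the $a_i$ and all their derivatives are $O(e^{-|s|})$.

The roots $\nu=\pm1,\pm3,\dots,\pm(2k-1)$ of $\pi$ are real and simple, and the $a_i$ are integrable. By Levinson's theorem \cite[Chapter 3, Theorem 8.1]{CL55}, the equation $\mathsf L\varphi=0$ has two bases of solutions $(\varphi_\nu^+)$ and $(\varphi_\nu^-)$ with
\begin{equation}\label{lev}
\partial_s^i\varphi_\nu^\pm=(\nu^i+o(1))e^{\nu s}\quad\text{as }s\to\pm\infty,\qquad0\leq i<2k.
\end{equation}
Let $\mathcal U^-$ be the span of the $\varphi_\nu^-$ with $\nu\geq1$, and let $\mathcal U^+$ be the span of the $\varphi_\nu^+$ with $\nu\leq1$. Their dimensions are $k$ and $k+1$.

\begin{lemma}\label{transverse}
Every solution of $\mathsf L\varphi=0$ lies in $\mathcal U^-+\mathcal U^+$.
\end{lemma}

\begin{proof}
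The solutions form a space of dimension $2k$. So it suffices to show that every $\varphi\in\mathcal U^-\cap\mathcal U^+$ is a multiple of $\varphi_0=\sech s$.

By symmetry, $\varphi_0\mathsf L\varphi-\varphi\mathsf L\varphi_0=\partial_s[\varphi,\varphi_0]$, where the bracket is bilinear in the derivatives of order less than $2k$. Its coefficients converge at $\pm\infty$ to those of the bracket of $\pi(\partial_s)$. For the latter, $[e^{s},e^{-s}]=\pi'(1)\neq0$. Now $[\varphi,\varphi_0]$ is constant, and it tends to $0$ as $s\to-\infty$. As $s\to+\infty$ it tends to $2c\,\pi'(1)$, where $c$ is the coefficient of $\varphi_1^+$ in $\varphi$. Hence $c=0$, and $\varphi$ and its derivatives are $O(e^{-|s|})$.

After subtracting a multiple of $\varphi_0$, we may assume that $V=\varphi\mathbf e$ is orthogonal to $V_0$. At distance $r$ from either pole we have $|\nabla^lV|\leq Cr^{1-l}$. So $V$ is the limit in $W^{k,2}(\Sp^{2k})$ of its truncations away from the poles, and
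\[
Q(V)=|\Sp^{2k-1}|\int\varphi\,\mathsf L\varphi\,ds=0.
\]
By Lemma \ref{hessian}, $V=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
Let $\gamma\in(j,j+1)$ and $F\in\cS^{\gamma-2k}$. We must solve $\mathsf L\varphi=f$, where $f=|w|^{2k}F\cdot\mathbf e$. We have $|f|\leq Ce^{\gamma s}$ for $s\geq0$ and $|f|\leq Ce^{s/2}$ for $s\leq0$. Here and below, $C$ is bounded by a constant times a seminorm of $F$.

On each half-line, variation of constants gives a solution
\[
\varphi^\pm(s)=\sum_\nu\varphi_\nu^\pm(s)\int_{s_\nu^\pm}^sc_\nu^\pm(t)f(t)\,dt,
\]
where $c_\nu^\pm(t)=O(e^{-\nu t})$ on that half-line by \eqref{lev}. We choose the endpoints
\[
s_\nu^+=\begin{cases}0,&\nu\leq j,\\+\infty,&\nu\geq j+1,\end{cases}\qquad
s_\nu^-=\begin{cases}0,&\nu\geq1,\\-\infty,&\nu\leq-1.\end{cases}
\]
Then $\varphi^+$ and its first $2k$ derivatives are bounded by $Ce^{\gamma s}$, and $\varphi^-$ and its first $2k$ derivatives are bounded by $Ce^{s/2}$.

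By Lemma \ref{transverse}, we can add to $\varphi^\pm$ elements of $\mathcal U^\pm$, chosen by a fixed linear rule, so that the Cauchy data at $s=0$ agree. Elements of $\mathcal U^\pm$ are $O(e^s)$ on the respective half-line, and $\gamma>1$, so the bounds persist. We obtain a solution $\varphi$ on $\R$ and set $\mathcal G_jF=\varphi\mathbf e$. This operator is linear. It depends on $j$ but not on $\gamma$.

Differentiating the equation bounds all derivatives of $\varphi$ by $Ce^{\gamma s}$ for $s\geq0$. This is the required estimate for $|w|\geq1$. Near the origin, $\mathcal G_jF=O(|w|^{1/2})$. In a smooth orthonormal frame along $\omega$, the linearization of $\cE_z$ is an elliptic system with smooth coefficients and principal part $(-\Delta)^k$. Cutting off a test function at radius $r$ produces an error $O(r^{1/2})$, so $\cL\mathcal G_jF=F$ holds across the origin in the sense of distributions. Interior elliptic estimates show that $\mathcal G_jF$ is smooth and give the required bounds for $|w|\leq1$.
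\end{proof}

\section{Further remarks and open questions}\label{APPB}

The topology of the target plays no role for harmonic maps. For $k=1$, the maps $u_i$ take values in a compact part of $\cN$ diffeomorphic to $D^{n+1}\times\Sp^2$, where $D^{n+1}$ is a disk. Every manifold of dimension at least $n+3$ contains a copy of this set times a disk of complementary dimension. We can put the product metric on that copy and extend it. Thus, for $k=1$, Theorems \ref{THM1} and \ref{THM2} hold for a suitable metric on any closed manifold of dimension at least $n+3$. In case (I) the same argument applies in dimension at least $n+6$.

The main question left open is whether $\dim\Sing(u)\leq n-3$ for stationary harmonic maps into real analytic targets, and in particular into round spheres. Our construction does not decide this, because the limit of the errors $h_\eps$ vanishes to infinite order on $K$. It does restrict the possible proofs. For $k=1$ and $\cH^{n-2}(K)=0$, the map $v_0:B_1\to\Sp^2$ of Section \ref{s4} has singular set $K$, and it is the strong $W^{1,2}$-limit of smooth maps whose tension fields are bounded in $C^\infty$. An argument for the round sphere must therefore distinguish the equation $\tau(v)=0$ from the same equation with a smooth right-hand side.

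Finally, Corollary \ref{COR1} characterizes the compact singular sets that lie in a plane of codimension $2k$, for $k=1,2$. It would be interesting to know which other closed sets of zero $\cH^{n-2k}$-measure occur.

\end{document}
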